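\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\epsilon}
\newcommand{\hvol}{\widehat{\rm vol}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
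\numberwithin{equation}{section}

\title[The volume minimizer in arbitrary characteristic]{Quasi-monomiality and finite generation of the normalized volume minimizer in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider excellent klt singularities of positive local volume, in any dimension and characteristic. We show that the normalized volume function has a unique minimizer up to rescaling. For perfect residue fields we prove, without resolution of singularities, that the minimizer is quasi-monomial and is an lc place of a complement, and we reduce the finite generation of its graded ring to a statement about divisors. As a consequence, finite generation holds for all klt threefold singularities with perfect residue field of characteristic $p>5$, including those of mixed characteristic.
\end{abstract}

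\maketitle

\section{Introduction}

In this paper there is no ground field. A singularity $x\in(X=\Spec R,\Delta)$ consists of an excellent normal local domain $(R,\fm,k)$ of dimension $n\ge1$ with a dualizing complex, and an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\bQ$-Cartier. We write $p\ge0$ for the characteristic of $k$.

For klt singularities of varieties in characteristic zero, Li \cite{Li18} proposed to minimize the normalized volume $\hvol(v)=A_{X,\Delta}(v)^n\vol(v)$ among valuations centered at $x$. In that setting the minimizer exists \cite{Blu18}, is unique up to rescaling \cite{XZ21} (see also \cite{BLQ24}), is quasi-monomial \cite{Xu20}, and has a finitely generated graded ring \cite{XZ25}. This theory has recently been extended to Fano fibration germs \cite{HMQWZ26}, and compared with Frobenius volumes of reductions modulo large primes \cite{TT26}. The proofs of the statements on the minimizer use resolution of singularities, Kawamata--Viehweg vanishing and, for quasi-monomiality, boundedness of complements.

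\subsection{Main Theorems}

We extend the uniqueness theorem of Xu and Zhuang to all characteristics, and describe the resulting valuation. Put
\[
\hvol(x,X,\Delta)=\inf_E A_{X,\Delta}(E)^n\vol(\ord_E),
\]
where $E$ runs over the prime divisors over $X$ with center $x$. In the last part of the theorem we use the following condition on $X$, which is a standard output of the minimal model program.

\begin{enumerate}
\item[(FG)] If $(X,\Delta')$ is klt and $E_1,\dots,E_r$ are divisors with center $x$ and $A_{X,\Delta'}(E_i)<1$, then the $R$-algebra
\[
\mathcal R(E_1,\dots,E_r)=\bigoplus_{m\in\bN^r}\{f\in R\mid \ord_{E_i}(f)\ge m_i\text{ for all }i\}
\]
is finitely generated.
\end{enumerate}

\begin{thm}\label{t-main}
Let $x\in(X,\Delta)$ be a klt singularity with $\hvol(x,X,\Delta)>0$.
\begin{enumerate}
\item The function $\hvol$ has a minimizer $v$, which is unique up to rescaling.
\item If $k$ is perfect, then $v$ is quasi-monomial. Moreover, there is an effective $\bR$-Cartier divisor $D$ such that $(X,\Delta+D)$ is lc and $A_{X,\Delta}(v)=v(D)$.
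\item If $k$ is perfect and $X$ satisfies {\rm(FG)}, then $\gr_vR$ is a finitely generated $k$-algebra.
\end{enumerate}
\end{thm}

The local volume is positive whenever $(X,\Delta)$ has a log resolution (Proposition \ref{p-positive}). The known cases of the minimal model program therefore give an unconditional statement.

\begin{thm}\label{t-three}
Let $x\in(X,\Delta)$ be a klt singularity with perfect residue field. Assume that $n=3$ and $p>5$, or that $n\le2$, or that $p=0$. Then $\hvol$ has a unique minimizer $v$ up to rescaling, $v$ is quasi-monomial, and $\gr_vR$ is finitely generated.
\end{thm}

Thus such a singularity, even in mixed characteristic, determines a canonical $n$-dimensional affine cone $\Spec\gr_vR$ over $k$.

\begin{cor}\label{c-algebraic}
Under the assumptions of Theorem \ref{t-three}, the number $\hvol(x,X,\Delta)$ is algebraic.
\end{cor}

\begin{rem}
We do not obtain the full stable degeneration theorem. For $n\ge4$ and $p>0$ we prove neither (FG) nor that every klt singularity has positive local volume. Parts (2) and (3) of Theorem \ref{t-main} are left open for imperfect $k$. We also make no claim that the cone is klt or K-semistable.
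\end{rem}

\subsection{Outline of the proof}

The main tool is an addition theorem (Theorem \ref{t-sum}). Given valuations $v_1,\dots,v_l$, it produces a valuation $w\ge\sum v_i$ whose log discrepancy is at most the sum of theirs. It refines the inequality for log canonical thresholds in \cite[Theorem 3.11]{XZ21}, and uses the same filtration. We replace multiplier ideals by test modules of the absolute integral closure. These do not compute log canonical thresholds, but we show in Section \ref{ss-formula} that they do compute the log discrepancy of each valuation. This is modeled on the Frobenius formula of Cascini--Musta\c t\u a--Schwede and Canton \cite{Can17}, and on Temkin's use of the different \cite{Tem16}. Existence and uniqueness then follow from convexity of the volume, in the spirit of \cite{BLQ24}.

For quasi-monomiality we count jets. If $\gr_vR$ had transcendence degree less than $n$, then some combination of its elements of degree at most $m$ would vanish at a general point to an order much larger than $m$. In Section \ref{s-qm} we use the addition theorem in auxiliary variables to convert this into a valuation of smaller normalized volume.

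Finally, in Section \ref{s-fg} we show that finitely many inequalities characterize the minimizer. As in \cite{LXZ22,XZ25}, we place $v$ in a small cone spanned by divisorial lc places. Any valuation obtained by adding these divisors satisfies the inequalities, and so equals $v$. This yields finite generation without any control of the singularities of the degeneration.

\section{Preliminaries}

\noindent{\bf Notation and Conventions:} Our terminology for pairs is that of \cite{Kol13}. We write $K$ for the fraction field of $R$ and $\omega_R$ for a canonical module. Valuations are real valued unless stated otherwise, and inequalities between them are meant on $R$. We use Perron's lemma (see \cite{Zar40}): finitely many nonnegative elements of a finitely generated subgroup of $\bR$ are $\bN$-linear combinations of some basis consisting of positive elements.

\subsection{Valuations}

Let $\Val_{X,x}$, or $\Val_R$, be the set of valuations of $K$ which are nonnegative on $R$ and positive on $\fm$, with the topology of pointwise convergence. For $v\in\Val_R$, put $\fa_\lambda(v)=\{f\in R\mid v(f)\ge\lambda\}$ and $\gr_vR=\bigoplus_\lambda\fa_\lambda(v)/\fa_{>\lambda}(v)$. We denote initial forms by $\bar f$, the valuation ring by $\cO_v$, and its residue field by $\kappa(v)$. Abhyankar's inequality says that
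\[
d(v):=\operatorname{trdeg}_k\gr_vR=\operatorname{rat.rk}v+\operatorname{trdeg}_k\kappa(v)\le n.
\]
A \emph{divisorial} valuation is a positive multiple of $\ord_E$, where $E$ is a prime divisor on a normalized blowup $Y$ of $X$. Its center need not be $x$. A valuation $v\in\Val_R$ is divisorial if and only if $\operatorname{trdeg}_k\kappa(v)=n-1$.

Viewing $0\ne\sigma\in\omega_R\otimes K$ as a rational section of $\omega_Y$, we set $A_\sigma(c\ord_E)=c(1+\ord_E\sigma)$. Choose $0\ne\sigma\in\omega_R$, an integer $q\ge1$ and $g\in R$ with $q(\dv\sigma+\Delta)=\dv g$. The log discrepancy of a divisorial valuation is
\begin{equation}\label{e-A}
A(v)=A_{X,\Delta}(v)=A_\sigma(v)-v(g)/q.
\end{equation}
For any other $v\in\Val_R$, we define $A_\sigma(v)$ and $A(v)$ as lower limits over divisorial valuations in $\Val_R$ tending to $v$. By Theorem \ref{t-formula}, this is the largest lower semicontinuous extension. In characteristic zero it is the function of \cite{JM12,BdFFU15}. We put $\Val_R^*=\{v\in\Val_R\mid A(v)<\infty\}$.

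Let $g_1,\dots,g_r$ be a regular system of parameters at a regular point of a birational model of finite type. Each $\alpha\in\bR^r_{>0}$ defines a monomial valuation $v_\alpha$ with $v_\alpha(g_i)=\alpha_i$. Such valuations are called \emph{quasi-monomial}. For $f\ne0$ in the local ring, $v_\alpha(f)$ is the minimum of finitely many integral linear forms in $\alpha$. If $\alpha$ is rational, then $v_\alpha$ is divisorial and $A_{\sigma_0}(v_\alpha)=\sum\alpha_i$, where $\sigma_0$ generates the canonical sheaf at the point.

\begin{lem}\label{l-basechange}
Let $R'$ be the completion of $R$ or of its strict henselization, with the pulled back boundary.
\begin{enumerate}
\item Every divisorial valuation over $R$ extends to one over $R'$ with the same log discrepancy.
\item Every divisorial $v'\in\Val_{R'}$ restricts to a divisorial valuation with the same log discrepancy.
\end{enumerate}
\end{lem}

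\begin{proof}
The map $R\to R'$ is regular. Hence for $E\subset Y$ as above, $Y_{R'}$ is normal, $E_{R'}$ is reduced, and $\omega_Y$ pulls back to the canonical sheaf. This gives (1). In (2), $\gr_{v'}R'$ is algebraic over $\gr_{v'}R$, so the restriction is some $c\ord_E$. The center of $v'$ on $Y_{R'}$ lies in the fiber over the generic point of $E$. This fiber has dimension zero, so the center is a component of $E_{R'}$.
\end{proof}

\subsection{Local volumes}\label{ss-vol}

By \cite{Cut14}, for $v\in\Val_R$ we have
\[
\vol(v):=\lim_{\lambda\to\infty}\frac{\ell(R/\fa_\lambda(v))}{\lambda^n/n!}=\inf_{\lambda}\frac{e(\fa_\lambda(v))}{\lambda^n}.
\]
Since $\vol(w)\le e(\fa)/w(\fa)^n$ for every $\fm$-primary ideal $\fa$, the volume is upper semicontinuous. Set $\hvol(v)=A(v)^n\vol(v)$ on $\Val_R^*$, and $\hvol(v)=+\infty$ elsewhere. For a klt singularity, upper semicontinuity gives $\hvol(v)\ge\hvol(x,X,\Delta)$ for all $v$.

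Suppose that $\hvol(x,X,\Delta)>0$. Then each $v\in\Val^*_R$ has positive volume, so its continuous extension to $\widehat R$ is finite on nonzero elements. Extension and restriction preserve convergence and graded rings. By Lemma \ref{l-basechange} they identify $\Val_R^*$ with $\Val_{\widehat R}^*$, preserving $A$ and $\vol$.

\emph{From here until the end of Section \ref{s-fg}, $R$ is complete.} Chevalley's lemma then shows that the ideals $\fa_\lambda(v)$ tend to zero $\fm$-adically, for every valuation $v\ge0$.

A \emph{$v$-basis} is a family $\{f_i\}\subset R$ whose initial forms are a basis of $\gr_vR$. If $w\in\Val_R$, then filtering $R/\fa_\lambda(w)$ by $v$ gives $\ell(R/\fa_\lambda(w))\le\#\{i\mid w(f_i)<\lambda\}$. Taking Laplace transforms, we get
\begin{equation}\label{e-count}
\vol(w)\le\liminf_{t\to0^+}t^n\sum_ie^{-tw(f_i)},\qquad \vol(v)=\lim_{t\to0^+}t^n\sum_ie^{-tv(f_i)}.
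\end{equation}
For a graded subalgebra $G'\subseteq\gr_vR$, we write $\vol(G')=\lim n!\lambda^{-n}\dim G'_{<\lambda}$ when the limit exists.

\begin{lem}\label{l-gain}
Let $v,w\in\Val_R$ with $w\ge(1-\delta)v$, where $0\le\delta<1$. Let $G'\subseteq\gr_vR$ be generated by initial forms of elements $h$ with $w(h)\ge v(h)$, and assume that $\vol(G')$ exists. If $0\ne f\in\fm$, $\bar f\in G'$ and $w(f)\ge(1+\theta)v(f)$ with $\theta\ge0$, then
\[
\vol(w)\le\frac{\vol(G')}{1+\theta}+\frac{\vol(v)-\vol(G')}{(1-\delta)^n}.
\]
In particular, if $w\ge v$ and $w(f)\ge(1+\theta)v(f)$, then $\vol(w)\le\vol(v)/(1+\theta)$.
\end{lem}

\begin{proof}
The graded $k[\bar f]$-module $G'$ is torsion free, hence free. Lift a homogeneous basis to elements $h_i$ with $w(h_i)\ge v(h_i)$, and extend $\{f^jh_i\}$ to a $v$-basis. Now apply \eqref{e-count} and sum the geometric series in $j$.
\end{proof}

\begin{lem}\label{l-convex}
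For $\theta>0$ there is $c(n,\theta)>0$ with the following property. If $v_0,v_1,w\in\Val_R$ satisfy $w\ge\frac12(v_0+v_1)$, and $v_1(f)\ge(1+\theta)v_0(f)$ for some $0\ne f\in\fm$, then
\[
\vol(w)\le\tfrac12(\vol(v_0)+\vol(v_1))-c(n,\theta)\vol(v_0).
\]
\end{lem}

\begin{proof}
Let $\fa_\bullet$ and $\fb_\bullet$ be the valuation ideals of $v_0$ and $v_1$. Lifting bases of the spaces $(\fa_a\cap\fb_b)/(\fa_{>a}\cap\fb_b+\fa_a\cap\fb_{>b})$, we obtain a family which is both a $v_0$-basis and a $v_1$-basis. Let $(a_i,b_i)$ be its values, and let $\lambda=jv_0(f)$ with $j\in\bN$. The number of indices with $a_i<(1+\theta/2)\lambda$ and $b_i\ge(1+\theta)\lambda$ is the length of the image of $\fb_{(1+\theta)\lambda}$ in $R/\fa_{(1+\theta/2)\lambda}$. This image contains that of $f^jR$, whose length is $\ell(R/\fa_{\theta\lambda/2})$. Apply \eqref{e-count} with $t=1/\lambda$ and the identity
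\[
2e^{-t(a+b)/2}=e^{-ta}+e^{-tb}-(e^{-ta/2}-e^{-tb/2})^2.
\]
This proves the lemma with $c=\frac{(\theta/2)^n}{2\cdot n!}(e^{-(2+\theta)/4}-e^{-(1+\theta)/2})^2$.
\end{proof}

\subsection{Test modules}

Let $R^+$ be the integral closure of $R$ in an algebraic closure of $K$. If $0\ne h\in R^+$ has minimal polynomial $T^e+a_1T^{e-1}+\dots+a_e$, put
\begin{equation}\label{e-plus}
v^+(h)=\min_i v(a_i)/i.
\end{equation}
For a valuation $v$, this is the least value of $h$ under the extensions of $v$. For a finite normal extension $R\subseteq R'\subseteq R^+$ we take $\omega_{R'}=\Hom_R(R',\omega_R)$, and we let $\Tr\colon\omega_{R'}\to\omega_R$ be evaluation at $1$.

If $p>0$, define, as in \cite{MS21},
\[
\tau_R(h)=\{\phi(h)\mid\phi\in\Hom_R(R^+,\omega_R)\}.
\]
We need the following two theorems about an excellent local domain $(B,\mathfrak n)$ of residue characteristic $p>0$.
\begin{enumerate}
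\item[(a)] $H^i_{\mathfrak n}(B^+)=0$ for $i<\dim B$ (\cite{HH92}, \cite[Theorem 5.1]{Bha20}).
\item[(b)] If $J\subseteq B$ has $r$ generators and $m\ge r$, then $\overline{J^m}\subseteq J^{m-r+1}\widehat{B^+}$, where the completion is $p$-adic (\cite[Theorem 7.1]{HH95}, \cite[Corollary 5.1]{RS24}).
\end{enumerate}

If $p=0$, put $\Omega_{R'}=H^0(Y,\omega_Y)$ for a resolution $Y$ of $\Spec R'$, and define $\tau_R(h)=\Tr(h\Omega_{R'})$ for any $R'\ni h$. This does not depend on $R'$. Indeed, pullback of forms shows that the trace maps between the modules $\Omega$ are surjective.

\begin{prop}\label{p-tau}
For nonzero $h,h'\in R^+$ the following hold.
\begin{enumerate}
\item[(T1)] $\tau(fh)=f\tau(h)$ for $f\in R$, and $\tau(h'h)\subseteq\tau(h)$.
\item[(T2)] $\Tr\tau_{R'}(h)=\tau_R(h)$.
\item[(T3)] $A_s(v)>v^+(h)$ for $0\ne s\in\tau(h)$ and every divisorial $v$.
\item[(T4)] If $h^N$ is integral over $(f_1,\dots,f_r)$, where $f_i\in R$, and $\ep>0$, then $\tau(h'h)\subseteq\sum\tau(h'f^\alpha)$. The sum is over $\alpha\in\bQ^r_{\ge0}$ with $\sum\alpha_i\ge(1-\ep)/N$.
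\item[(T5)] $\tau_{R[[z]]}(z^{1-1/N}h)=\tau_R(h)[[z]]$ inside $\omega_R[[z]]$, for all $N\ge1$.
\item[(T6)] If $R$ is regular, $f\in R$, $t\in\bQ_{>0}$ and $t\ord_\fm(f)<1$, then $\tau(f^t)=\omega_R$.
\end{enumerate}
Moreover, $\tau(h)\ne0$.
\end{prop}

\begin{proof}
(T1) and (T2) follow from the definitions and adjunction. Together with (T6) for a regular ring over which $R$ is finite, they give $\tau(h)\ne0$.

For (T3), we first show that $\tau(1)\subseteq H^0(Y,\omega_Y)$ for every normalized blowup $Y$. This is clear if $p=0$. If $p>0$, we use an argument of Ma (cf.\ \cite{MS21}). Write $Y=\operatorname{Proj}B$ for a Rees algebra $B$ with homogeneous maximal ideal $\mathfrak n$, and let $Z\subset Y$ be the closed fiber. By the Sancho de Salas sequence, the kernel of $H^n_\fm(R)\to H^n_Z(Y,\cO_Y)$ comes from $H^n_{\mathfrak n}(B)$. The projection $B_{\mathfrak n}\to R$ extends to $B_{\mathfrak n}^+\to R^+$, and $\dim B_{\mathfrak n}=n+1$. So by (a) this kernel dies in $H^n_\fm(R^+)$. Matlis duality gives the inclusion.

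Now let $v=\ord_E$, and apply the inclusion to some $R'\ni h$. We can write $s=\Tr(hs')$, with $s'$ regular along all divisors lying over $E$. Hence $\ord_E(s)\ge\lfloor v^+(h)\rfloor$, which is (T3).

For (T4), take $m\gg0$ and an extension $R'$ containing $h$, $h'$ and the elements $f_i^{1/Nm}$. Let $J$ be the ideal generated by the latter. Then $h\in\overline{J^m}$. If $p>0$ we use (b), noting that each $\phi$ extends to $\widehat{R^+}$. If $p=0$ we use Skoda's theorem $\overline{J^m}\Omega_{R'}\subseteq J^{m-r+1}\Omega_{R'}$. Its proof by the Koszul complex needs only the relative Kawamata--Viehweg vanishing theorem, which holds for excellent $\bQ$-schemes \cite{Mur21}.

If $p=0$, then (T5) follows by base change of a resolution. Also (T6) follows from the inequality $v(f)\le A_{X}(v)\ord_\fm(f)$ \cite[Proposition 5.10]{JM12}, which shows that $f^{-t}\omega_R$ pulls back into $\Omega_{R'}$.

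Assume $p>0$. By (a) and local duality, $\Ext^i_S(S^+,S)=0$ for $i>0$ when $S$ is complete and regular. Hence $\Ext_S^1(S^+,M)=0$ for every finite $S$-module $M$. In (T6), extending $\ord_\fm$ to $R^+$ shows that $f^t\notin\fm R^+$. So some linear map $R^+\to k$ does not kill $f^t$, and it lifts to a map $R^+\to R$.

For (T5), it suffices to treat $N=1$, by (T2) for the extension $R[[z^{1/N}]]$. Put $T=R[[z]]$. Expanding $\phi|_{R^+}$ in powers of $z$ gives $\tau_T(h)\subseteq\tau_R(h)[[z]]$. Conversely, $z\mapsto0$ extends to a retraction $T^+\to R^+$. Given $\phi_0\colon R^+\to\omega_R$, the composite $T^+\to\omega_R=\omega_T/z\omega_T$ lifts to $\omega_T$. Indeed, if $R$ is finite over a regular ring $S$, then by adjunction we only need to lift a map $S[[z]]^+\to S$ to $S[[z]]$. Thus $\tau_T(h)$ surjects onto $\tau_R(h)$, and Nakayama's lemma finishes the proof.
\end{proof}

\section{Addition of valuations}

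In this section we express log discrepancies through test modules, prove the addition theorem, and deduce that there is a unique minimizer.

\subsection{A formula for the log discrepancy}\label{ss-formula}

For $v\in\Val_R$, set
\[
A^\tau_\sigma(v)=\sup\{v^+(h)-v(s/\sigma)\mid 0\ne h\in R^+,\ 0\ne s\in\tau(h)\}.
\]
This function is lower semicontinuous by \eqref{e-plus}. Changing $\sigma$ alters $A_\sigma$ and $A^\tau_\sigma$ by the same continuous function.

\begin{thm}\label{t-formula}
We have $A_\sigma=A_\sigma^\tau$ on $\Val_R$.
\end{thm}

We shall need some control of the approximating divisors. Fix a complete regular local ring $S_0$ of positive dimension, and a set $\mathcal D\subseteq\Val_{S_0}$ of divisorial valuations. For a local inclusion $S_0\subseteq R$, we call $v\in\Val_R$ \emph{approximable} if either $A_\sigma^\tau(v)=\infty$, or there is a net of divisorial valuations $v_j\to v$ in $\Val_R$ with
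\[
v_j|_{S_0}\in\mathcal D\quad\text{and}\quad\limsup A_\sigma(v_j)\le A_\sigma^\tau(v).
\]
For $\rho>0$, the \emph{Gauss extension} $v[\rho]$ of $v$ to $R[[z]]$ is given by $v[\rho](\sum a_iz^i)=\min_i(v(a_i)+i\rho)$. If $v$ is divisorial and $\rho$ is commensurable with its values, then $v[\rho]$ is a monomial combination of two transversal divisors. It is then divisorial, with
\begin{equation}\label{e-gauss}
A_\sigma(v[\rho])=A_\sigma(v)+\rho.
\end{equation}

\begin{lem}\label{l-gauss}
For $W\in\Val_{R[[z]]}$ we have $A^\tau_\sigma(W)\ge A^\tau_\sigma(W|_R)+W(z)$, with equality if $W=v[\rho]$. If $v$ is approximable, so is $v[\rho]$.
\end{lem}

\begin{proof}
The inequality follows from (T5) by letting $N\to\infty$. Let $W=v[\rho]$, let $0\ne h\in R[[z]]^+$, and put $\lambda=W^+(h)$. By \eqref{e-plus}, some power $h^N$ is integral over $\fa_{N\lambda}(W)$. This ideal is generated by elements $az^i$ with $a\in R$. By (T4), $\tau(h)$ lies in a sum of modules $\tau(bz^\beta)$ with $b\in R^+$ and $v^+(b)+\beta\rho\ge(1-\ep)\lambda$. By (T1) and (T5), $\tau(bz^\beta)\subseteq z^{\lfloor\beta\rfloor}\tau_R(b)[[z]]$. Therefore $W(s/\sigma)\ge(1-\ep)\lambda-A^\tau_\sigma(v)-\rho$ for $s\in\tau(h)$, which proves the equality. The last assertion follows from \eqref{e-gauss}, since $v[\rho]$ depends continuously on $(v,\rho)$.
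\end{proof}

Let $R'$ be the normalization of $R$ in a finite separable extension $L/K$, and let $\sigma'=\Tr_{L/K}(\cdot)\,\sigma$ be the pullback of $\sigma$. For $w\in\Val_{R'}$ over $v$, let $L_w/K_v$ be the extension of completions, and put
\[
\delta(w/v)=\inf_{f\in L_w^\times}\big(v(\Tr_{L_w/K_v}f)-w(f)\big)\in[0,\infty).
\]
By linearity of the trace, $\delta$ is additive in towers. Suppose that $v=\ord_E$, with ramification index $e$ and different exponent $d$. Then $\delta(w/v)=\min_j(\lfloor\frac{j+d}e\rfloor-\frac je)=\frac{d+1}e-1$. So for divisorial valuations
\begin{equation}\label{e-different}
A_{\sigma'}(w)=A_\sigma(v)+\delta(w/v).
\end{equation}

\begin{lem}\label{l-finite}
We have $A^\tau_{\sigma'}(w)=A^\tau_\sigma(v)+\delta(w/v)$. If $v$ is approximable, so is $w$.
\end{lem}

\begin{proof}
Use $\sigma$ and $\sigma'$ to view test modules inside $K$ and $L$. Since $L\otimes K_v=\prod_{w'|v}L_{w'}$, we have
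\begin{equation}\label{e-tr1}
v(\Tr f)\ge\min_{w'|v}\big(w'(f)+\delta(w'/v)\big)\qquad(f\in L).
\end{equation}
By weak approximation, for any $\ep,C>0$ there is $f\in L^\times$ with
\begin{equation}\label{e-tr2}
v(\Tr f)\le w(f)+\delta(w/v)+\ep,\qquad w'(f)\ge w(f)+C\quad(w'\ne w).
\end{equation}

Let $0\ne s\in\tau_{R'}(h)$. Take such an $f$ with $C$ large, and multiply it by an element of $R$ so that $f/s\in R'$. Then $\Tr f\in\tau_R(hf/s)$ and $v^+(hf/s)=w^+(h)+w(f/s)$. Hence $w^+(h)-w(s)\le A^\tau_\sigma(v)+\delta(w/v)+\ep$. This proves the inequality $\le$.

If $L/K$ is Galois, then $A^\tau_{\sigma'}(w')$ and $\delta(w'/v)$ do not depend on $w'$, and the inequality $\ge$ follows from (T2) and \eqref{e-tr1}. In general, apply the Galois case to the Galois closure, over $K$ and over $L$.

Let $v_j\to v$ be an approximating net, and take $f$ as in \eqref{e-tr2} with $C>\delta(w/v)+\ep$. By \eqref{e-tr1}, some $w_j$ over $v_j$ satisfies $w_j(f)+\delta(w_j/v_j)\le v_j(\Tr f)$. Minimal polynomials show that the values of the $w_j$ on each element of $L^\times$ are eventually bounded. So a subnet converges to some $w'$ over $v$. As $w'(f)\le v(\Tr f)$, we have $w'=w$. Along the subnet, $\limsup\delta(w_j/v_j)\le\delta(w/v)+\ep$. Since $\ep$ is arbitrary, \eqref{e-different} shows that $w$ is approximable.
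\end{proof}

\begin{lem}\label{l-tower}
Let $w\in\Val_{R[[y]]}$ and $u=w|_R$. If $u$ is approximable, so is $w$. If $w$ is divisorial, so is $u$, and $A_\sigma^\tau(u)=A_\sigma(u)$ implies $A_\sigma^\tau(w)=A_\sigma(w)$.
\end{lem}

\begin{proof}
Suppose first that some $P\in R[y]$ has initial form transcendental over $\gr_uR$. We may assume that $P\in\fm R[y]$. Put $Q=P+y^N$, where $N\gg0$ is invertible in $k$. Then $Q$ is a distinguished polynomial with the same initial form as $P$. So $R[[y]]$ is finite and generically separable over $R[[Q]]$, and $w$ restricts to a Gauss extension of $u$ there. Both assertions follow from Lemmas \ref{l-gauss} and \ref{l-finite}, together with \eqref{e-gauss} and \eqref{e-different}.

This case covers every divisorial $w$. Indeed, $\gr_wR[[y]]=\gr_wR[y]$ has transcendence degree at most one over $\gr_uR$. So $d(w)=n+1$ forces $d(u)=n$ and the existence of $P$.

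For general $w$, define $w^\rho(f)=w[\rho](f(y+z))$. Apply Lemma \ref{l-gauss} to the two presentations $R[[y]][[z]]=R[[y+z]][[z]]$. We get
\[
A^\tau_\sigma(w^\rho)+\rho\le A^\tau_\sigma(w[\rho])=A^\tau_\sigma(w)+\rho.
\]
Extend $w|_{K(y)}$ to $\overline K(y)$, and put $\rho_0=\sup_{a\in\overline K}w(y-a)\in(0,\infty]$. The corresponding extension of $w^\rho$ satisfies $w^\rho(y-a)=\min\{w(y-a),\rho\}$. Thus $w^\rho\to w$ as $\rho\nearrow\rho_0$, first on polynomials and then, by truncation, on power series. For $\rho<\rho_0$, choose $a$ with $w(y-a)>\rho$. Then $w^\rho$ is the Gauss valuation in the variable $y-a$. Any nonzero $P\in R[y]$ with $P(a)=0$ therefore has transcendental initial form for $w^\rho$. By the first case $w^\rho$ is approximable, and hence so is $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-formula}]
By the Cohen--Gabber theorem \cite[Expos\'e VI]{ILO14}, $R$ is finite and generically separable over $V[[x_2,\dots,x_n]]$, where $V$ is a complete discrete valuation ring with residue field $k$. For $V$ the theorem follows from (T3) and (T6). Take $S_0=V$ and $\mathcal D=\Val_V$. By Lemmas \ref{l-tower} and \ref{l-finite}, $A^\tau_\sigma=A_\sigma$ on the divisorial valuations in $\Val_R$, and every $v\in\Val_R$ is approximable. Since $A^\tau_\sigma$ is lower semicontinuous, the theorem follows.
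\end{proof}

\subsection{The addition theorem}

Let $v_1,\dots,v_l$ be valuations, each of which is divisorial or lies in $\Val_R^*$. Assume that the closures of their centers have only $x$ in common. Let $\fc_\lambda$ be the ideal generated by all $f\in R$ with $\sum v_i(f)\ge\lambda$, and put
\[
\chi(f)=\sup\{\lambda/N\mid N\ge1,\ f^N\in\fc_\lambda\}.
\]
A valuation $w$ satisfies $w\ge\sum v_i$ if and only if $w\ge\chi$.

\begin{thm}\label{t-sum}
There is $w\in\Val_R^*$ with
\[
w\ge v_1+\dots+v_l\quad\text{and}\quad A(w)\le A(v_1)+\dots+A(v_l).
\]
Moreover, there is $0\ne c_0\in R$ such that, for any given $0\ne c\in c_0R$, one can choose $w$ with $w(c)=\chi(c)$.
\end{thm}

\begin{proof}
Put $a=\sum A(v_i)$. In the notation of \eqref{e-A}, let $I(h)=\tau(g^{1/q}h)/\sigma$. Since $\Delta\ge0$, (T3) for the prime divisors on $X$ shows that $I(h)\subseteq R$. By (T3) and Theorem \ref{t-formula},
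\begin{equation}\label{e-I}
v_i(b)\ge v_i^+(h)-A(v_i)\qquad(b\in I(h)).
\end{equation}

Consider functions $\psi\colon R\to[0,\infty]$ with $\psi(0)=\infty$, $\psi(1)=0$ and
\[
\psi(f+f')\ge\min\{\psi(f),\psi(f')\},\quad\psi(ff')\ge\psi(f)+\psi(f'),\quad\psi(f^N)=N\psi(f).
\]
The function $\chi$ is one of them. Define $\psi^+$ by \eqref{e-plus}, and call $\psi$ \emph{admissible} if $\psi(b)\ge\psi^+(h)-a$ for all $h$ and all $b\in I(h)$. An admissible $w\in\Val_R$ satisfies $A(w)\le a$. This follows from Theorem \ref{t-formula}, because $g\tau(h)/\sigma=I(g^{1-1/q}h)$.

\emph{Step 1: $\chi$ is admissible, and finite on $R\setminus\{0\}$.} Let $\lambda=0$ or $0<\lambda<\chi^+(h)$. For sufficiently divisible $N$, the coefficients of the minimal polynomial of $h$ satisfy $a_i^{N/i}\in\fc_{N\lambda}$. So $h^N$ is integral over $\fc_{N\lambda}$. Choose generators $f_j$ of this ideal with $\sum_iv_i(f_j)\ge N\lambda$. By (T4), $I(h)\subseteq\sum I(f^\alpha)$. By \eqref{e-I}, each $b\in I(f^\alpha)$ has $\sum v_i(b)\ge(1-\ep)\lambda-a$. Hence
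\[
I(h)\subseteq\fc_{(1-\ep)\lambda-a},
\]
and $\chi$ is admissible. We have $\fc_\lambda\subseteq\sum\fa_{\lambda/l}(v_i)$, so $\bigcap\fc_\lambda=0$ by Chevalley's lemma. As $I(f)\ne0$, the same inclusion gives $\chi(f)<\infty$ for $f\ne0$.

\emph{Step 2: the element $c_0$.} Let $S\subseteq R$ be finite with $S$ regular. For $0\ne f\in R$, put $M_f=\bigcup_{t>0}\tau(f^t)$. Since $f$ divides a nonzero element of $S$, (T2) and (T6) give $\Tr M_f=\omega_S$. Also $M_{ff'}\subseteq M_f\cap M_{f'}$. A finite $S$-module is linearly compact, so there is $s\in\bigcap_fM_f$ whose trace generates $\omega_S$. Put $c_0=gs/\sigma$. Then for $c\in c_0R$ and $f\ne0$, we have $c\in I(f^t)$ for some $t>0$.

\emph{Step 3: passing to a valuation.} We adapt Berkovich's proof that the spectrum of a Banach ring is nonempty \cite{Ber90}. If $\psi$ is admissible and $\psi(e)<\infty$, define the increasing limit
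\[
\psi_e(f)=\lim_{j\to\infty}\big(\psi(e^jf)-j\psi(e)\big).
\]
Then $\psi_e\ge\psi$ and $\psi_e(ef)=\psi(e)+\psi_e(f)$. Moreover $\psi_e$ is admissible, because $I(e^jh)=e^jI(h)$ and the minimal polynomial of $e^jh$ has coefficients $e^{ij}a_i$.

Let $\mathcal P$ be the set of admissible $\psi\ge\chi$ such that $\psi(cf)=\chi(c)+\psi(f)$ for all $f$. It contains $\chi_c$ and is closed under suprema of chains, so it has a maximal element $w$. Let $f\ne0$, and choose $t>0$ with $c\in I(f^t)$. The coefficient $a_i$ of the minimal polynomial of $f^t$ is divisible by $f^{ti}$ in $R^+$. As $R$ is normal, $w^+(f^t)\ge tw(f)$. Admissibility gives $tw(f)\le\chi(c)+a$, so $w(f)$ is finite. For $0\ne e\in R$ we now have $w_e\in\mathcal P$, whence $w_e=w$. Thus $w$ is a valuation. It is centered at $x$ because $w\ge\sum v_i$.
\end{proof}

\begin{cor}\label{c-restrict}
Let $T=R[[t_1,\dots,t_m]]$, with the pulled back boundary. Let $v'$ be a divisorial valuation over $T$ with $v'(\fm)>0$, and let $0\ne F\in T$. Then there is $w\in\Val_R^*$ with
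\[
w\ge v'|_R,\qquad w(F(0))\ge v'(F),\qquad A(w)\le A(v')-\sum v'(t_i).
\]
\end{cor}

\begin{proof}
Take $\mu>v'(F)$. Theorem \ref{t-sum} gives $W\ge v'+\mu\sum\ord_{t_i}$ on $T$ with $A(W)\le A(v')+m\mu$. Put $w=W|_R$. Then $w(F(0))\ge\min\{W(F),\mu\}\ge v'(F)$, and Lemma \ref{l-gauss} gives $A(w)\le A(W)-\sum W(t_i)$.
\end{proof}

\subsection{Existence and uniqueness}

From now on $(X,\Delta)$ is klt, or is the completion of a klt singularity.

\begin{thm}\label{t-unique}
If $\hvol(x,X,\Delta)>0$, there is a unique minimizer $v$ with $A(v)=1$. If $v_j$ is a net with $A(v_j)\to1$ and $\limsup\vol(v_j)\le\vol(v)$, then for every $\ep>0$ we eventually have $(1-\ep)v\le v_j\le(1+\ep)v$.
\end{thm}

\begin{proof}
Let $v_0,v_1$ have log discrepancy $1$ and volume less than $(1+c(n,\theta))\hvol(x,X,\Delta)$. Theorem \ref{t-sum} gives $w\ge\frac12(v_0+v_1)$ with $A(w)\le1$, so that $\vol(w)\ge\hvol(x,X,\Delta)$. By Lemma \ref{l-convex}, $v_1\le(1+\theta)v_0$.

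Hence a normalized minimizing net is Cauchy for the distance $\sup_{0\ne f\in\fm}|\log(v_1(f)/v_0(f))|$, and all such nets have the same limit $v\in\Val_R$. The volume is continuous for this distance and $A$ is lower semicontinuous. So $v$ is a minimizer with $A(v)=1$.
\end{proof}

\begin{prop}\label{p-positive}
We have $\hvol(x,X,\Delta)>0$ if and only if, for each $0\ne f\in R$, the ratio $\ord_E(f)/A(E)$ is bounded as $E$ runs over the divisors with center $x$. This holds if $(X,\Delta)$ has a log resolution. Positivity passes to the completed strict henselization.
\end{prop}

\begin{proof}
Assume positivity, and let $v$ be as in Theorem \ref{t-unique}. Adding $v$ and $t\ord_E$, and using Lemma \ref{l-gain}, we get $1+t\ord_E(f)/v(f)\le(1+tA(E))^n$ for $0\ne f\in\fm$. So $\ord_E(f)\le nA(E)v(f)$.

Conversely, let $R$ be finite and generically separable over a regular ring $S$ with residue field $k$. By \eqref{e-A}, \eqref{e-different} and the hypothesis, there is $C$ such that $A_S(w|_S)\le CA(w)$ for all divisorial $w\in\Val_R$. By (T3) and (T6), $w\le CA(w)\ord_{\fm_S}$ on $S$. Hence $\vol(w)\ge(CA(w))^{-n}$. By Lemma \ref{l-basechange}, the same $C$ works for the completed strict henselizations of $R$ and $S$.

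If $Y$ is a log resolution, then $A(E)\ge\ep A_Y(E)$ for some fixed $\ep>0$. Applying (T3) and (T6) at the center of $E$ on $Y$ gives $\ord_E(f)\le A_Y(E)\max_{y\in Y}\ord_y(f)$.
\end{proof}

\section{The minimizer is quasi-monomial}\label{s-qm}

In this section and the next, $k$ is perfect, $\hvol(x,X,\Delta)>0$, and $v$ is the minimizer with $A(v)=1$. We write $G=\gr_vR$ and $d=d(v)$.

Choose $x_1,\dots,x_n\in\fm$ such that $\bar x_1,\dots,\bar x_d$ is a transcendence basis of $G$, with $x_1=p$ in mixed characteristic. By prime avoidance we can add terms of high order, leaving $p$ unchanged, to obtain a system of parameters. If $\operatorname{char}K=p>0$, we also arrange that the $dx_i$ form a basis of $\Omega_K$. To do so, first correct each $x_i$ by a term $h^pf$, and then do the prime avoidance with a $p$-th power. Now $R$ is finite and generically separable over
\[
S=V[[x_2,\dots,x_n]],\qquad V=W(k)\text{ or }k[[x_1]].
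\]

\begin{lem}\label{l-strong}
There is a net of $\bQ$-valued divisorial valuations $v_j\to v$ in $\Val_R$ with $A(v_j)\to1$, such that each $f\in\cO_v$ eventually lies in $\cO_{v_j}$. For every $\ep>0$, we eventually have $v_j\ge(1-\ep)v$.
\end{lem}

\begin{proof}
The restriction $u$ of $v$ to $S_0=V[[x_2,\dots,x_d]]$ is monomial in $x_1,\dots,x_d$. For a linear map $\pi\colon\sum_{i\le d}\bQ v(x_i)\to\bQ$ close to the inclusion into $\bR$, let $u_\pi$ be the monomial valuation with weights $\pi(v(x_i))$. Let $\mathcal D$ be the set of these $u_\pi$. By the equality in Lemma \ref{l-gauss}, $u$ is approximable. By Lemmas \ref{l-tower} and \ref{l-finite}, so is $v$. This gives the net.

For fixed $0\ne a\in S_0$, we have $u_\pi(a)=\pi(u(a))$ once $\pi$ is close enough to the inclusion. So each element of $\cO_u$ eventually lies in $\cO_{v_j}$. Let $f\in\cO_v$. Since $\kappa(v)/\kappa(u)$ is algebraic, $v(P(f))>0$ for some monic $P\in\cO_u[T]$. Eventually $v_j(P(f))>0$ too, and then $f\in\cO_{v_j}$. The last assertion follows from Theorem \ref{t-unique} and upper semicontinuity of the volume.
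\end{proof}

\subsection{Counting jets}

\begin{thm}\label{t-abhyankar}
We have $d=n$, and $G\otimes_k\bar k$ is a domain.
\end{thm}

\begin{proof}
The completed strict henselization $R'$ has a unique normalized minimizer $v'$, by Proposition \ref{p-positive} and Theorem \ref{t-unique}. It is Galois invariant, so its valuation ideals descend to $R$, and $\gr_{v'}R'=\gr_{v'}R\otimes_k\bar k$. By Lemma \ref{l-basechange}, $A(v'|_R)\le A(v')$, and the local volume of $R'$ is at most that of $R$. Hence $v'|_R=v$.

We may therefore assume that $k=\bar k$. We will prove that
\begin{equation}\label{e-jets}
\dim G_{\le m}>\binom{M-1+d}{d}\quad\Longrightarrow\quad M\le ndm
\end{equation}
for positive integers $m$ and $M$. This gives $\dim G_{\le m}=O(m^d)$, and so $d=n$ because $\vol(v)>0$.

\emph{Step 1: a relation of order $M$.} Let the $f_i\in R$ lift a homogeneous basis of $G_{\le m}$. By Perron's lemma, there are $g_1,\dots,g_r\in K$ whose values form a positive basis of the group generated by the $v(f_i)$, such that all nonnegative differences $v(f_i)-v(f_{i'})$ have nonnegative coordinates. Write $v(f_i)=v(g^{\alpha_i})$ with $\alpha_i\in\bZ^r$, and let $\theta_i\in\kappa(v)$ be the residue of $f_i/g^{\alpha_i}$. Let $\kappa$ be the field generated over $k$ by the $\theta_i$, with a separating transcendence basis $y_1,\dots,y_e$. Then $e+r\le d$.

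Introduce variables $z=(z_1,\dots,z_e)$ and $z'=(z_1',\dots,z_r')$. Let $\mathsf T\colon\kappa\to\kappa[[z]]$ be the Taylor homomorphism, with $y\mapsto y+z$. As a $\kappa$-vector space via $\mathsf T$, the ring $\kappa[[z,z']]/(z,z')^M$ has dimension at most $\binom{M-1+d}d$. So there are $c_i\in\kappa$, not all zero, with
\begin{equation}\label{e-relation}
\sum_i\theta_i\,\mathsf T(c_i)(1+z')^{-\alpha_i}\in(z,z')^M.
\end{equation}
Discard the indices with $c_i=0$. Among the remaining $\alpha_i$, let $\alpha$ be the one for which $\lambda=v(g^\alpha)$ is largest. Then $\lambda\le m$ and $\alpha-\alpha_i\in\bN^r$.

Choose an \'etale $k[y]$-algebra $B_0$ with fraction field $\kappa$, containing all $\theta_i$ and $c_i^{\pm1}$. Lift it to an \'etale $R[y]$-algebra $B$ with $B/\fm B=B_0$. We may take $B$ to be a domain. With lifts $\tilde c_i\in B$, set
\[
F=\sum_if_i\tilde c_is^{\alpha-\alpha_i}\in B[s_1,\dots,s_r].
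\]

\emph{Step 2: a valuation detecting the relation.} Let $\Lambda\subset\cO_v$ be a finitely generated $R$-algebra which contains the $f_i/g^{\alpha_i}$ and has image $B_0$ in $\kappa(v)$. Let $\fp$ be the kernel of $\Lambda\to B_0$, let $\widehat\Lambda$ be the $\fp$-adic completion, and lift $y$ to a tuple $b$ in $\Lambda$. By \'etaleness there is an $R$-algebra map
\[
\iota\colon B\to\widehat\Lambda[[z]],\qquad y\mapsto b+z,
\]
which induces $\mathsf T$ modulo $\fp$.

Fix a rational number $\eta$ with $0<\eta<v(\fp)/M$, and let $v_j$ be as in Lemma \ref{l-strong}. Eventually $\Lambda\subset\cO_{v_j}$, $v_j(\fp)>M\eta$ and $v_j(g_i)>0$. Then $\iota$ and $s_i\mapsto g_i(1+z_i')$ define a map $B[s]\to\widehat\cO_{v_j}[[z,z']]$. Let $v'$ be the pullback of the Gauss extension of $v_j$ in which all variables have weight $\eta$. By \eqref{e-relation}, the image of $F$ lies in $g^\alpha(\fp+(z,z')^M)$. Hence
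\[
v'(F)\ge v_j(g^\alpha)+M\eta.
\]
On $K(y,s)$, the function $v'$ is the Gauss extension of $v_j$ in the coordinates $z_i=y_i-b_i$ and $z_i'=s_i/g_i-1$. We have $dy\wedge ds=g_1\cdots g_r\,dz\wedge dz'$, and $B[s]$ is \'etale over $R[y,s]$. So $v'$ is a divisorial valuation over $B[s]$, and
\[
A(v')=A(v_j)+\sum v'(s_i)+(e+r)\eta.
\]

\emph{Step 3: returning to $X$.} Since $v'$ is positive on $(\fm,s)$, the closure of its center contains a $k$-point of $\Spec B_0\times\{s=0\}$. The completed local ring there has the form $R[[y',s]]$. Extend $v'$ to it by Lemma \ref{l-basechange}. The constant term of $F$ is
\[
f=\sum_{\alpha_i=\alpha}f_i\tilde c_i(0).
\]
Each $\tilde c_i(0)$ is a unit and the $\bar f_i$ are independent, so $v(f)=\lambda$. Corollary \ref{c-restrict} gives $w\in\Val_R^*$ with
\[
w\ge v_j,\qquad w(f)\ge v_j(g^\alpha)+M\eta,\qquad A(w)\le A(v_j)+d\eta.
\]
In particular $\lambda>0$. For any $\ep>0$ and large $j$, we have $w\ge(1-\ep)v$ and $w(f)\ge(1-\ep)(\lambda+M\eta)$. Apply Lemma \ref{l-gain} to $w/(1-\ep)$, use $\hvol(w)\ge\hvol(v)$, and pass to the limit. We obtain
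\[
1+M\eta/m\le(1+d\eta)^n.
\]
Letting $\eta\to0$ proves \eqref{e-jets}.
\end{proof}

\subsection{A regular model}\label{ss-model}

We now uniformize $v$. For related results on Abhyankar valuations, see \cite{KK05,Tei14}.

Since $d=n$, the valuation $u=v|_S$ is monomial. Let $v=v^1,\dots,v^e$ be its extensions to $K$, and put $\nu=\min_iv^i$ on $R$. By \eqref{e-plus}, $\gr_\nu R$ is integral over $\gr_uS=k[\bar x_1,\dots,\bar x_n]$. It embeds in the product of the fraction fields of the $\gr_{v^i}R$, which are finite over $k(\bar x_1,\dots,\bar x_n)$. Hence $\gr_\nu R$ is finitely generated.

By weak approximation and clearing denominators, there is $b\in\fm$ with $v^i(b)\ge v(b)+1$ for $i>1$. For $0\ne f\in R$ we then have
\begin{equation}\label{e-peak}
\nu(b^Nf)=v(b^Nf)\qquad\text{whenever }N\ge v(f).
\end{equation}

\begin{prop}\label{p-qm}
The valuation $v$ is quasi-monomial. Moreover, given nonzero $f_1,\dots,f_l\in R$, there are divisorial $u_1,\dots,u_r\in\Val_R$ with
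\[
\sum u_i\le v,\qquad\sum_iu_i(f_j)=v(f_j)\ \text{ for all }j,\qquad\sum A(u_i)=1.
\]
\end{prop}

\begin{proof}
Choose finitely many $z_j\in\fm$, including $b$ and generators of $\fm$, whose initial forms generate $\gr_\nu R$. Then the ideal $\{\nu\ge\lambda\}$ is generated by the monomials $z^\beta$ with $\sum\beta_j\nu(z_j)\ge\lambda$. Since $v\ge\nu$, \eqref{e-peak} gives the following.
\begin{enumerate}
\item[$(*)$] Each $f\in R[z^{\pm1}]$ is an $R$-linear combination of Laurent monomials in $z$ of value at least $v(f)$.
\end{enumerate}
So the $v(z_j)$ generate the value group $\Gamma\cong\bZ^r$. Choose a homomorphism $\gamma\mapsto[\gamma]$ from $\Gamma$ to Laurent monomials such that $v([\gamma])=\gamma$, and put $y_j=z_j/[v(z_j)]$. By $(*)$, the residues of the $y_j$ generate $\kappa(v)$.

The kernel of $R[y^{\pm1}]\to\kappa(v)$ has finitely many generators. By $(*)$, they are $R[y^{\pm1}]$-linear combinations of elements $[\gamma]$ with $\gamma>0$. Apply Perron's lemma to these $\gamma$ to get a basis $\gamma_1,\dots,\gamma_r$, and put $g_i=[\gamma_i]$. The center of $v$ on $B=R[y^{\pm1},g_1,\dots,g_r]$ is then the ideal $(g_1,\dots,g_r)$. Its residue field is $\kappa(v)$, so its height is $r$ by the dimension formula. Thus the center is a regular point, and $v=v_{\gamma}$ is monomial there with weight vector $\gamma=(\gamma_1,\dots,\gamma_r)$.

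Shrink $\Spec B$ around the center so that it is regular, $\dv(g_1\cdots g_r)$ is snc, and the canonical sheaf has a generator $\sigma_0$. The valuations $v_j$ of Lemma \ref{l-strong} are eventually centered on $\Spec B$, and then $A_{\sigma_0}(v_j)\ge\sum_i v_j(g_i)$. So $A_{\sigma_0}(v)\ge\sum\gamma_i$, and equality holds by lower semicontinuity.

Since the $\gamma_i$ are rationally independent, $\alpha\mapsto v_\alpha(f)$ is linear near $\gamma$ for each $f\in K^\times$. In particular, $A(v_\alpha)$ is given by a single rational linear form, both at $\gamma$ and at nearby rational $\alpha$. Write $\gamma=\sum c_i\alpha^{(i)}$ with $c_i>0$ and with rational $\alpha^{(i)}$ sufficiently close to $\gamma$. Then $u_i=c_iv_{\alpha^{(i)}}$ satisfy the two equalities. The inequality holds because $\alpha\mapsto v_\alpha(f)$ is concave for $f\in R$.
\end{proof}

\section{Finite generation}\label{s-fg}

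\subsection{Finitely many inequalities determine the minimizer}

\begin{prop}\label{p-finite}
There are nonzero $f_1,\dots,f_l\in\fm$ such that $v$ is the only $w\in\Val_R$ with $A(w)\le1$ and $w(f_j)\ge v(f_j)$ for all $j$.
\end{prop}

\begin{proof}
We include $x_1,\dots,x_n$ and $b$ among the $f_j$. Let $w$ satisfy the inequalities, and put $\beta=w(b)-v(b)\ge0$. Then $w|_S\ge u$, and so $w\ge\nu$ by \eqref{e-plus}. Taking $N=\lceil v(f)\rceil$ in \eqref{e-peak}, we get $w(f)\ge v(f)-N\beta$. Hence
\begin{equation}\label{e-lip}
w\ge(1-C\beta)v,\qquad C=1+1/v(\fm).
\end{equation}
If $\beta=0$, then $w\ge v$, and Lemma \ref{l-gain} gives $w=v$. So we only have to exclude $\beta>0$. Replacing $w$ by the valuation that Theorem \ref{t-sum} gives for $v/2$ and $w/2$, we may also assume that $w\ge v/2$.

By Theorem \ref{t-abhyankar}, $\kappa(v)\otimes_k\bar k$ is a function field of transcendence degree $n-r$ over $\bar k$. A flag valuation on it, together with the grading, attaches to $G\otimes\bar k$ a semigroup generating $\bZ^n$. The degree is a linear form on $\bZ^n$, and $\dim G_{<\lambda}$ counts the elements of degree less than $\lambda$. We use the theorem on semigroups of lattice points \cite[Part I]{KK12}: such counts are asymptotic to the volume of the corresponding part of the cone spanned by the semigroup. Consequently $\vol(G')$ exists for all sufficiently large finitely generated graded subalgebras $G'\subseteq G$, and tends to $\vol(v)$. So we can choose the $f_j$ such that $G'=k[\bar f_1,\dots,\bar f_l]$ has $\vol(G')\ge(1-\ep)\vol(v)$, with $\ep$ as small as we like.

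Put $\delta=\min\{C\beta,\frac12\}>0$ and $\theta=\delta/(Cv(b))$. By minimality of $v$, Lemma \ref{l-gain} and \eqref{e-lip},
\[
1\le\frac{\vol(w)}{\vol(v)}\le\frac{1-\ep}{1+\theta}+\frac{\ep}{(1-\delta)^n}\le1-\frac{(1-\ep)\delta}{Cv(b)+1}+2^{n+1}\ep\delta.
\]
This is impossible once $\ep$ is small in terms of $n$, $C$ and $v(b)$.
\end{proof}

\begin{cor}\label{c-complement}
There are real numbers $t_j\ge0$ such that, for $D=\sum t_j\dv f_j$, the pair $(X,\Delta+D)$ is lc and $v(D)=1$.
\end{cor}

\begin{proof}
Consider the set of $a\in\bR^l$ for which some $w\in\Val_R$ has $A(w)\le1$ and $w(f_j)\ge a_j$ for all $j$. It is stable under decreasing the coordinates, and it is convex by Theorem \ref{t-sum}. By Proposition \ref{p-finite}, $(v(f_j))_j$ is a boundary point. A supporting hyperplane gives $D$ with $v(D)=1$ and $w(D)\le A(w)$ on $\Val_R^*$. For an arbitrary divisor $E$, adding $v$ and $\ord_E$ gives $w$ with
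\[
0\le A(w)-w(D)\le A(E)-\ord_E(D).\qedhere
\]
\end{proof}

\subsection{From divisors to the minimizer}

\begin{thm}\label{t-fg}
Let $f_1,\dots,f_l$ be as in Proposition \ref{p-finite}, and let $u_i=c_i\ord_{E_i}$ be given by Proposition \ref{p-qm}. If $\mathcal R(E_1,\dots,E_r)$ is finitely generated, then so is $G$.
\end{thm}

\begin{proof}
Let $\chi$ and $c_0$ be attached to $u_1,\dots,u_r$ as in Theorem \ref{t-sum}. Every valuation provided by that theorem satisfies the inequalities of Proposition \ref{p-finite}, and so equals $v$. Therefore
\[
\chi(c_0f)=v(c_0f)\qquad\text{for all }f\in R.
\]
Let $h_1,\dots,h_N\in R$ be homogeneous generators of $\mathcal R(E_1,\dots,E_r)$. We claim that every valuation $w\ge0$ on $R$ satisfies
\begin{equation}\label{e-dominate}
w(h_j)\ge v(h_j)\text{ for all }j\quad\Longrightarrow\quad w\ge v.
\end{equation}
Indeed, the hypothesis gives $w(h_j)\ge\sum_iu_i(h_j)$. Each $f\ne0$ is a combination of monomials in the $h_j$ of multidegree $(\ord_{E_i}f)_i$. So $w\ge\sum u_i$, that is, $w\ge\chi$. Hence $w(c_0f^m)\ge v(c_0f^m)$ for all $m$, and the claim follows.

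The fraction field of $G$ is finitely generated over $k$. So it suffices to show that $G$ is integral over $G_1=k[\bar h_1,\dots,\bar h_N]$. Suppose that some $\bar f$ is not. Then there is a real valuation $\xi$ of this field which is nonnegative on $G_1$ and has $\xi(\bar f)<0$. The formula $h\mapsto(v(h),\xi(\bar h))$ defines a valuation of $K$ with values in $\bR^2$, ordered lexicographically.

We use Gabber's weak local uniformization theorem \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO14}. It provides a regular integral scheme $Y$, dominant, generically finite and of finite type over $X$, such that $\dv(fh_1\cdots h_N)$ has snc support on $Y$ and an extension of our valuation has a center on $Y$. The components through this center have values $(a_i,b_i)>0$. For small $\ep>0$, the monomial valuation $w$ with weights $a_i+\ep b_i>0$ satisfies
\[
w(h_j)=v(h_j)+\ep\xi(\bar h_j)\ge v(h_j),\qquad w(f)=v(f)+\ep\xi(\bar f)<v(f).
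\]
This contradicts \eqref{e-dominate}.
\end{proof}

\section{Applications}

We now deduce the statements of the introduction. The ring $R$ is no longer assumed to be complete.

\begin{proof}[Proof of Theorem \ref{t-main}]
Part (1) follows from Theorem \ref{t-unique} and the comparison with $\widehat R$ in Section \ref{ss-vol}.

In the proof of Proposition \ref{p-qm}, the elements $b$ and $z_j$ can be chosen in the dense subring $R\subseteq\widehat R$. Then $(*)$ holds over $R$ by faithful flatness, and the same proof gives a regular model over $X$. The $f_j$ of Proposition \ref{p-finite} can also be chosen in $R$: add generators of $\fm$ to the list, and change the other members by elements of a high power of $\fm\widehat R$. Now (2) follows from Corollary \ref{c-complement} and Lemma \ref{l-basechange}.

For (3), let $u_i=c_i\ord_{E_i}$ be as in Theorem \ref{t-fg}, viewed over $X$. The nonnegative numbers $A(u_i)-u_i(D)$ have sum $1-v(D)=0$. So each $E_i$ is an lc place of $(X,\Delta+D)$. Choose rational $t_j'$ with $(1-2\ep)t_j\le t_j'\le(1-\ep)t_j$, and put $\Delta'=\Delta+\sum t_j'\dv f_j$. Then $(X,\Delta')$ is klt, and $A_{X,\Delta'}(E_i)<1$ for small $\ep$. By (FG), $\mathcal R(E_1,\dots,E_r)$ is finitely generated. This remains true over $\widehat R$, so Theorem \ref{t-fg} applies.
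\end{proof}

\begin{proof}[Proof of Theorem \ref{t-three}]
In these cases projective log resolutions exist. For klt pairs with real coefficients that are projective and birational over $X$, the cone and basepoint-free theorems hold, and the minimal model program with scaling exists and terminates. See \cite{CP19,BMP23} for $n=3$ and $p>5$, \cite{Tan18} for $n=2$, and \cite{LM22} for $p=0$. In particular, the local volume is positive by Proposition \ref{p-positive}.

Condition (FG) is a standard consequence of these results. A minimal model program from a log resolution gives a $\bQ$-factorial model $Y\to X$ extracting exactly the $E_i$. The crepant boundary on $Y$ is effective and klt, so $Y$ is of Fano type over $X$. Finiteness of minimal models follows as in \cite[Lemma 7.1]{BCHM10}; see also \cite{Sti21} for threefolds. Together with the basepoint-free theorem, it gives the finite generation of $\bigoplus_mH^0(Y,-\sum m_iE_i)$, as in \cite[Corollary 1.1.9]{BCHM10}. We conclude by Theorem \ref{t-main}.
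\end{proof}

\begin{proof}[Proof of Corollary \ref{c-algebraic}]
We may assume that $R$ is complete. Write $v=v_\gamma$ as in Proposition \ref{p-qm}. Choose a $v$-basis $\{f_i\}$ consisting of monomials in lifts of finitely many generators of $\gr_vR$. For $\alpha$ near $\gamma$, we have $v_\alpha(f_i)=\alpha\cdot\beta_i$ for all $i$, where $\beta_i\in\bZ^r$ is the degree of $\bar f_i$. The multigraded Hilbert series of $\gr_vR$ is rational, so $\Psi(\alpha)=\lim_{t\to0^+}t^n\sum e^{-t\alpha\cdot\beta_i}$ is a rational function over $\bQ$.

Let $L$ be the rational linear form giving $A(v_\alpha)$. By \eqref{e-count}, $L^n\Psi\ge\hvol(x,X,\Delta)$ at rational points near $\gamma$, with equality at $\gamma$. So the local volume is a critical value of a rational function over $\bQ$, and is therefore algebraic.
\end{proof}

\end{document}
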